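\documentclass[leqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbf R}
\newcommand{\Sp}{\mathbf S^2}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\RE}{Re}

\numberwithin{equation}{section}

\begin{document}

\title[Merging for the Boltzmann equation]{Finite time merging of
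  solutions for the hard sphere Boltzmann equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study backward uniqueness for the Boltzmann equation for hard
spheres in the whole space. For every $N$, we construct a continuum of
nonnegative continuous solutions, decaying at order $N$ in position
and velocity, which start from distinct data and become equal in finite
time. The data are arbitrarily close to a local Maxwellian with smooth,
compactly supported density. We also prove that no merging occurs if
the decay in velocity is faster than every power.
\end{abstract}
\maketitle

\section{Introduction}
\label{sec:intro}

We consider the Boltzmann equation for a gas of hard spheres,
\begin{equation}\label{eq:B}
  \partial_t f+v\cdot\nabla_x f=Q(f,f),\quad t\in[0,T],\ x\in\R^3,\ v\in\R^3.
\end{equation}
Here $Q(f,g)=Q^+(f,g)-g\,Lf$, where
\begin{equation*}
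  Q^+(f,g)=\frac1{4\pi}\int_{\R^3}\int_{\Sp}|v-v_*|f(v_*')g(v')\,d\sigma dv_*,
  \quad Lf=\int_{\R^3}|v-v_*|f(v_*)\,dv_*,
\end{equation*}
and $v',v'_*=\frac12(v+v_*\pm|v-v_*|\sigma)$. The question addressed in
this paper is whether $f(T)$ determines $f(0)$. We show that it does
not, even for bounded solutions with any prescribed number of moments.
\smallbreak

The irreversibility expressed by the $H$ theorem (see \cite{Vi10} for a
discussion) does not answer this question. The heat equation also has a
monotone entropy, and yet parabolic flows with regular coefficients are
injective \cite{LiMa60}. Likewise, if the factor $|v-v_*|$ is replaced
by a bounded kernel, then $Q$ is locally Lipschitz on
$L^\infty_xL^1_v$, and Gronwall's lemma in $L^1_{x,v}$ applies in both
time directions to integrable solutions with bounded density. For soft
cut-off kernels, the flow near a global Maxwellian of small mass is even
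a one-parameter group \cite{BGGL16}. For hard spheres near vacuum, the
contraction arguments of \cite{IlSh84,BeTo85} do not see the sign of
$Q$, so they also give uniqueness in both directions. They require a
particle to cross the whole gas with a small probability of collision.
To our knowledge, backward uniqueness for \eqref{eq:B} had been left
undecided without this smallness.
\smallbreak

The known counterexamples concern forward uniqueness. In the space
homogeneous case, energy may come in from infinite velocities
\cite{We99}. On the torus, two renormalized solutions with the same
initial datum have been constructed in the recent preprints
\cite{OAI26a,OAI26b}. Our solutions, by contrast, lie in a class where
the forward problem is solved by a contraction
(Proposition~\ref{prop:cauchy}).
\smallbreak

The mechanism can be seen on a toy model. Perturb a cloud of gas by
beams of speed $2^n$ and signed intensity $a_n$. Suppose that each beam
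is attenuated by a factor $e^{-\Theta}$ as it crosses the cloud, and
that afterwards a fraction $c$ of the next, faster beam is scattered
onto its trajectory. The perturbation leaves no trace if
\begin{equation}\label{eq:toy}
  e^{-\Theta}a_n+c\,a_{n+1}=0,\quad\text{that is,}\quad
  a_n=a_0\left(-e^{-\Theta}/c\right)^n.
\end{equation}
Thus $|a_n|$ is a power of the speed, and this power is as negative as we
please if $\Theta$ can be increased with $c$ fixed. On the other hand,
\eqref{eq:toy} has no nontrivial rapidly decreasing solution. Both
features persist for \eqref{eq:B}. We write $\jp v=(1+|v|^2)^{1/2}$ and
$M(v)=(2\pi)^{-3/2}e^{-|v|^2/2}$.

\begin{definition}[Solution]
A solution to \eqref{eq:B} is a continuous function $f$ on
$[0,T]\times\R^6$ such that $\jp v^5f$ is bounded and, for all $(t,x,v)$,
\begin{equation*}
  f(t,x+tv,v)=f(0,x,v)+\int_0^tQ(f,f)(\tau,x+\tau v,v)\,d\tau .
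\end{equation*}
\end{definition}

\begin{theorem}\label{theo:merge}
Let $N\ge6$. There exists a nonnegative $\rho\in C_c^\infty(\R^3)$ with
the following property. For every $\eps>0$, there are $T\in(0,\eps)$
and nonnegative solutions $(f_\xi)_{\xi\in[0,1]}$ to \eqref{eq:B} such
that
\begin{equation*}
  |f_\xi(t,x,v)-\rho(x)M(v)|\le\eps\jp x^{-N}\jp v^{-N},
  \quad 0\le t\le T,
\end{equation*}
and, for all $\xi\ne\xi'$,
\begin{equation*}
  f_\xi(0)\ne f_{\xi'}(0),\qquad f_\xi(T)=f_{\xi'}(T).
\end{equation*}
\end{theorem}

The order of decay in velocity cannot be taken infinite:

\begin{theorem}\label{theo:unique}
Let $f$ and $g$ be two solutions to \eqref{eq:B}. Suppose that for some
$\beta>1$, $\jp x^\beta\jp v^q(|f|+|g|)$ is bounded for every $q$. If
$f(T)=g(T)$, then $f=g$ on $[0,T]$.
\end{theorem}

\begin{remark}[Renormalized solutions]
The solutions in Theorem~\ref{theo:merge} have finite entropy and finite
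second moments, and they conserve mass, momentum and energy. We may
continue all of them after time $T$ by the same DiPerna--Lions solution
\cite{DiLi89}. This gives a continuum of global renormalized solutions
which coincide for all $t\ge T$.
\end{remark}

\begin{remark}
The functions $f_\xi$ are $C^1$ along characteristics, and we claim no
further smoothness. The construction uses the whole space, since fast
particles must travel through an almost empty region before they reach
the cloud.
\end{remark}

Cascades to infinity are a classical source of counterexamples to
backward uniqueness, see e.g.\ \cite{Mi74}. There the coefficients are
adjusted at every step, whereas here one fixed cloud has to serve for all
speeds. It consists of a thin rod, opaque only along its axis, between
two small balls. In reversed time the rod amplifies and the balls reflect
(Section~\ref{sec:cloud}), much as a coherent perfect absorber in optics
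is a laser run backwards \cite{CGCS10}. In Section~\ref{sec:linear}, we
deduce that the equation linearized at $\rho M$, with zero final datum,
defines a surjective operator with nontrivial kernel. This property is
stable under perturbation, and Theorem~\ref{theo:merge} follows.

\section{The Cauchy problem}
\label{sec:cauchy}

From now on we count time from $T$. Setting $F(s,x,v)=f(T-s,x,-v)$ turns
\eqref{eq:B} into
\begin{equation}\label{eq:rev}
  (\partial_s+v\cdot\nabla_x)F=-Q(F,F),
\end{equation}
and the initial datum of $f$ is now carried by $s=T$. Let
$B=\{|x|\le2\}$. For $k>4$ and $p\ge2$, we use the weight
\begin{equation*}
  \varphi(s,x,v)=\jp v^{-k}\left(8p+|x-sv|\right)^{-p},
\end{equation*}
which is constant along characteristics. We denote by $X=X_k$ the space
of continuous functions on $[0,1]\times\R^6$ with
$\|h\|=\sup|h|/\varphi<\infty$, and by $\|h\|_s$ the same supremum over
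times in $[0,s]$.

\subsection{Estimates on the collision operator}

Write $v'=v+u$ and $v'_*=v+w$. Carleman's representation \cite{Ca57}
reads
\begin{equation}\label{eq:carleman}
  Q^+(f,g)(v)=\frac1\pi\int_{\R^3}\frac{g(v+u)}{|u|}
  \int_{u^\perp}f(v+w)\,dw\,du .
\end{equation}
The measure $|u|^{-1}dw\,du=\delta(u\cdot w)\,du\,dw$ is symmetric in
$(u,w)$, and so is $Q^+$ in $(f,g)$. We have
\begin{equation*}
  Q(M,h)+Q(h,M)=Kh-\nu h,\quad Kh=2Q^+(M,h)-M\,Lh,\quad \nu=LM,
\end{equation*}
with $|v|\le\nu(v)\le|v|+C$ and $\inf\nu>0$. Set
$K^\sharp h=2Q^+(M,h)+M\,Lh$, so that $|Kh|\le K^\sharp|h|$.

Let $m\ge0$ be radial and rapidly decreasing, and let
$m_1(t)=\int_{\R^2}m(t,w)\,dw$. Write $u=r|v|n$ in \eqref{eq:carleman},
and parametrize the unit vector $n$ by $t=n\cdot v$ and by its azimuth
$\psi$ around $v$. For $v\ne0$, we get
\begin{equation}\label{eq:gain}
  2Q^+(m,h)(v)=\frac{2|v|}{\pi}\int_{|t|<|v|}\int_0^{2\pi}\int_0^\infty
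  m_1(t)\,h(v+r|v|n)\,r\,dr\,d\psi\,dt .
\end{equation}
The next lemma expresses the smallness of the gain term in high
polynomial weights, in the spirit of \cite{Ar83,GMM17}.

\begin{lemma}\label{lem:gain}
{\rm (i)} For $q>4$, there exists $C$ such that
\begin{equation*}
  2Q^+(m,\jp\cdot^{-q})(v)\le\frac{5\|m\|_{L^1}}{q-2}\jp v^{1-q}+C\jp v^{-q}.
\end{equation*}
{\rm (ii)} The function $\kappa=K^\sharp\varphi/(\nu\varphi)$ is bounded
on $[0,1]\times B\times\R^3$, and on this set
\begin{equation*}
  \limsup_{|v|\to\infty}\kappa\le\frac8{k-2},\qquad
  \limsup_{|x-sv|\to\infty}\kappa\le\frac4{k+p-2}.
\end{equation*}
\end{lemma}

\begin{proof}
All the quantities are bounded for bounded $v$, so let $|v|\ge1$. For
$w=v+r|v|n$, we have $|w|^2=|v|^2-t^2+(r|v|+t)^2$. Since
$1+|v|^2-t^2\ge\jp v^2/\jp t^2$ and
$\jp{r|v|+t}^2\ge r^2|v|^2/(2\jp t^2)$, we infer
\begin{equation}\label{eq:wv}
  \jp w\ge c\,\jp v\jp r/\jp t .
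\end{equation}
For fixed $(t,r)$, $|w|/|v|\to\jp r$ as $|v|\to\infty$. Since
$\int_0^\infty\jp r^{-q}r\,dr=1/(q-2)$, dominated convergence in
\eqref{eq:gain} gives (i).

For $x\in B$, $8p+|x-sv|$ is comparable to $1+s\jp v$. Hence
\eqref{eq:wv} yields
\begin{equation}\label{eq:dom}
  \frac{\varphi(s,x,w)}{\varphi(s,x,v)}\le C\jp t^{k+p}\jp r^{-k}.
\end{equation}
Fix $t$ and $r>0$. For $|v|$ large, $|w|\ge|v|$, so
$|x-sw|\ge|x-sv|-4$. As $(1+\frac4{8p})^p\le2$, the upper limit of the
left hand side of \eqref{eq:dom} as $|v|\to\infty$ is at most
$2\jp r^{-k}$. If $|x-sv|\to\infty$, then $s|v|\to\infty$, and the limit
is $\jp r^{-k-p}$. We conclude by Fatou's lemma, the term
$M\,L\varphi\le C\jp vM$ being negligible.
\end{proof}

The following estimate is of the type used near vacuum in \cite{BeTo85}.

\begin{lemma}\label{lem:bilinear}
There exists $C$ such that for all $y,v\in\R^3$,
\begin{equation*}
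  \int_0^1\left(Q^+(\varphi,\varphi)+\varphi\,L\varphi\right)(s,y+sv,v)\,ds
  \le C\varphi(0,y,v).
\end{equation*}
\end{lemma}

\begin{proof}
We have $\varphi(s,y+sv,v+u)\le C\jp{v+u}^{-k}\jp{y-su}^{-p}$, and
$\int_0^1\jp{y-su}^{-p}ds\le C\jp u^{-1}$. This settles the term
$\varphi L\varphi$. If $u\perp w$, then
\begin{equation*}
  |y-su|^2+|y-sw|^2\ge|y|^2,\qquad |v+u|^2+|v+w|^2\ge|v|^2 .
\end{equation*}
By the first inequality,
\begin{equation*}
  \int_0^1\jp{y-su}^{-p}\jp{y-sw}^{-p}ds\le
  C\jp y^{-p}\left(\jp u^{-1}+\jp w^{-1}\right).
\end{equation*}
By symmetry, it remains to check that
\begin{equation*}
  \iint\delta(u\cdot w)\jp u^{-1}\jp{v+u}^{-k}\jp{v+w}^{-k}du\,dw\le C\jp v^{-k}.
\end{equation*}
This is clear for $|v|\le1$, so let $|v|\ge1$. Where $|v+u|<|v|/2$, both
$|u|$ and $|v+w|$ exceed $|v|/2$. Integrating first in $w\in u^\perp$, we
find a contribution $O(|v|^{2-k}|v|^{-2})$. Where $|v+u|\ge|v|/2$, we
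integrate first in $u\in w^\perp$, which gives $O(|v|^{1-k})$, and then
use $\int|w|^{-1}\jp{v+w}^{-k}dw\le C/|v|$.
\end{proof}

\subsection{Existence and forward uniqueness}

\begin{proposition}\label{prop:cauchy}
Let $k\ge20$, and let $\rho\ge0$ be smooth and supported in $B$. There
exist $r_0,\delta_0,C_0>0$ such that the following holds for
$0<T\le\delta\le\delta_0$. If $F_T$ is continuous and
$|F_T-\rho M|\le2\delta\varphi(T)$, then \eqref{eq:rev} has a unique
solution on $[0,T]$ with $F(T)=F_T$ and $|F-\rho M|\le r_0\varphi$. It
satisfies $|F-\rho M|\le C_0\delta\varphi$, and it is nonnegative if
$F_T$ is.
\end{proposition}

\begin{proof}
Since $Q(M,M)=0$, the equation for $g=F-\rho M$ is
\begin{equation*}
  -(\partial_s+v\cdot\nabla_x)g+\rho\nu g=\rho Kg+Q(g,g)+Mv\cdot\nabla\rho .
\end{equation*}
We integrate it from $s=T$ along characteristics, keeping the damping
$\rho\nu$ in the integrating factor. By Lemma~\ref{lem:gain},
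$K^\sharp\varphi\le(\nu/2+C)\varphi$ for $x\in B$. The integral of
$\rho\nu$ against the integrating factor is at most $1$, so the term
$\rho Kg$ defines an operator of norm at most $1/2+CT$ for
$\|\cdot\|_T$. The quadratic term is a bounded bilinear map by
Lemma~\ref{lem:bilinear}. The datum and the source contribute at most
$2\delta+CT$. We thus have a contraction on a ball of small radius
$r_0$, with a fixed point of norm $O(\delta)$.

For the sign, replace $Q^+(F,F)$ by $Q^+(|F|,|F|)$. This changes $g$ into
$|\rho M+g|-\rho M$ in the gain terms, which is a $1$-Lipschitz function
of $g$ vanishing at $0$. The same argument solves the modified equation.
Its solution satisfies $-(\partial_s+v\cdot\nabla_x)F+F\,LF\ge0$, so it
is nonnegative if $F_T$ is, and then it solves \eqref{eq:rev}.
\end{proof}

\section{Backward uniqueness: proof of Theorem~\ref{theo:unique}}
\label{sec:unique}

Let $F$ and $G$ be the solutions to \eqref{eq:rev} associated with $f$
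and $g$. Set $h=F-G$ and $H=(F+G)/2$. Then $h(0)=0$, and
\begin{equation*}
  (\partial_s+v\cdot\nabla_x)h=h\,LH+H\,Lh-2Q^+(H,h).
\end{equation*}
By assumption, $|H|\le\jp x^{-\beta}m(v)$ for some radial, rapidly
decreasing $m$. In particular $|LH|\le C_1\jp x^{-\beta}\jp v$. Since
$\beta>1$,
\begin{equation*}
  A=\sup_{x,v}\int_0^T\jp{x-\tau v}^{-\beta}\jp v\,d\tau<\infty .
\end{equation*}
For $q>4$, let $n(s)$ be the supremum of $\jp v^q|h|$ over
$[0,s]\times\R^6$, which is finite. Integration along characteristics
and Lemma~\ref{lem:gain}~(i) give
\begin{equation*}
  n(s)\le e^{C_1A}\left(\frac{5A\|m\|_{L^1}}{q-2}\,n(s)
  +C_q\int_0^sn(s')\,ds'\right).
\end{equation*}
Neither $A$, $C_1$ nor $m$ depends on $q$. For $q$ large, the first term
is absorbed by the left hand side, and Gronwall's lemma yields $h=0$.

\section{Construction of the cloud}
\label{sec:cloud}

The behavior of very fast particles in the cloud $\rho M$ will be reduced
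to a stationary problem, which involves only their position and their
direction. Let $\theta(x,y)$ be the integral of $\rho$ on the segment
$[x,y]$. Given $z_0\ge5$, set $b(c)=\frac2\pi\max(c,0)^{z_0-3}$, which is
a $C^1$ function, and
\begin{align*}
  \cK U(x,\omega)&=\int_{\Sp}b(\omega\cdot\omega')U(x,\omega')\,d\omega',\\
  \cJ S(x,\omega)&=\int_0^\infty e^{\theta(x,x-r\omega)}
  \rho(x-r\omega)S(x-r\omega,\omega)\,dr .
\end{align*}

\begin{proposition}\label{prop:cloud}
For every $z_0\ge5$, there exists a smooth $\rho\ge0$, supported in $B$,
such that $I+\cJ\cK$ is not surjective on $C(B\times\Sp)$.
\end{proposition}

\subsection{The rod and the two balls}

Write $x=(x_1,x')$ and $e=(1,0,0)$. We fix three smooth nonnegative
functions:
\begin{itemize}
\item $\alpha$ is even, supported in $[-1/2,1/2]$, and has integral $1$;
\item $\beta\le1$ is equal to $1$ on $[0,1]$, and to $0$ on $[2,\infty)$;
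\item $\zeta$ is radial on $\R^3$, and positive exactly on the open unit
  ball.
\end{itemize}
For parameters $\eta,\gamma,\eps>0$, we set
\begin{equation*}
  \rho(x)=\Theta\,\alpha(x_1)\beta\Big(\frac{|x'|}\eps\Big)
  +\frac\eta\eps\sum_\pm\zeta\Big(\frac{x\mp e}\eps\Big),
  \qquad e^\Theta=\frac\gamma{\eps^2}.
\end{equation*}
We shall first fix $\eta$, then a compact interval of $(0,\infty)$ for
$\gamma$, and finally let $\eps\to0$. Unless otherwise stated, constants
may depend on the first two choices. The support of $\rho$ is contained
in the union of the rod $\cC=\{|x_1|\le1/2,\ |x'|\le2\eps\}$ and of the
balls $B_\pm=\{|x\mp e|\le\eps\}$.

Let $\cS$ be the space of continuous functions on
$(\cC\cup B_+\cup B_-)\times\Sp$ which have a continuous gradient in
$\omega$ over $B_\pm$. The operator $\cA=\cK\cJ$ acts on $\cS$, and with
$\omega_{xy}=(x-y)/|x-y|$,
\begin{equation}\label{eq:A}
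  \cA S(x,\omega)=\int b(\omega\cdot\omega_{xy})\,e^{\theta(x,y)}
  S(y,\omega_{xy})\frac{\rho(y)}{|x-y|^2}\,dy .
\end{equation}
If $U+\cJ\cK U=\cJ G$, then $S=G-\cK U$ solves $S+\cA S=G$. It is
therefore enough to make $I+\cA$ non-surjective on $\cS$.

On the balls, we use the norm $\sup(|S|+|\nabla_\omega S|)$. On the rod,
we use $\sup|S|/W$, where
\begin{gather*}
  W(x,\omega)=\sqrt\eps+E_+(x)\mathbf 1_{\omega\cdot e>-1/2}
  +E_-(x)\mathbf 1_{\omega\cdot e<1/2},\\
  E_+(x)=\exp\Big(-\Theta\int_{x_1}^\infty\alpha\Big),\qquad E_-(x)=E_+(-x).
\end{gather*}
We split $\cA$ into four blocks, with indices $c$ for the rod and $b$ for
the balls. For instance, $\cA_{bc}$ maps functions on the rod to
functions on the balls.

\begin{lemma}\label{lem:rod}
As $\eps\to0$,
\begin{equation*}
  \|\cA_{cc}\|\le C\sqrt\eps\,\Theta^3,\qquad
  \|\cA_{bc}\|\le C\sqrt\eps\,\Theta,\qquad \|\cA_{cb}\|\le C .
\end{equation*}
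\end{lemma}

\begin{proof}
We shall use $e^{-\Theta}\le E_\pm\le1$, $\eps^2e^\Theta=\gamma$, and
\begin{equation}\label{eq:masses}
  \int_\cC\rho\le C\eps^2\Theta,\qquad
  \sup_x\int_\cC\frac{\rho(y)}{|x-y|^2}\,dy\le C\eps\Theta,\qquad
  \int_{B_\pm}\rho\le C\eps^2 .
\end{equation}
Along a segment, arc length is at most $|dx_1|+|dx'|$, and $x'$ varies by
at most $4\eps$ inside $\cC$. Each ball contributes $O(1)$ to $\theta$.
Hence
\begin{equation}\label{eq:theta}
  e^{\theta(x,y)}\le C\,E_+(x)/E_+(y)\quad\text{if }y_1\le x_1 .
\end{equation}

Let $x,y\in\cC$. If $|\omega_{xy}-e|>1/4$ and $|\omega_{xy}+e|>1/4$, then
$|x-y|\le C\eps$ and $e^\theta\le C$. These points $y$ contribute at most
$C\eps\Theta\le C\sqrt\eps\,\Theta\,W(x,\omega)$ to \eqref{eq:A}, when
$|S|\le W$. By symmetry, it remains to consider
$|\omega_{xy}-e|\le1/4$. In this case
$W(y,\omega_{xy})=\sqrt\eps+E_+(y)$, and $b(\omega\cdot\omega_{xy})$
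vanishes unless $\omega\cdot e>-1/2$. By \eqref{eq:masses} and
\eqref{eq:theta}, the term $E_+(y)$ contributes at most
$C\eps\Theta E_+(x)$. For the term $\sqrt\eps$, we use $e^\theta\le C$ if
$|x-y|\le1/\Theta$, and $e^\theta\le Ce^\Theta E_+(x)$ otherwise. Its
contribution is at most
\begin{equation*}
  C\sqrt\eps\left(\eps\Theta+e^\Theta E_+(x)\,\Theta^2\,\eps^2\Theta\right)
  \le C\sqrt\eps\,\Theta^3\left(\sqrt\eps+E_+(x)\right).
\end{equation*}
This proves the first estimate.

If $x\in B_+$ and $y\in\cC$, then $|x-y|\ge1/4$ and
$\omega_{xy}=e+O(\eps)$. By \eqref{eq:theta},
$e^\theta W(y,\omega_{xy})\le C(\sqrt\eps\,e^\Theta+1)$. So
\eqref{eq:A} and its gradient in $\omega$ are bounded by
$C\eps^2\Theta(\sqrt\eps\,e^\Theta+1)\le C\sqrt\eps\,\Theta$.

If $x\in\cC$ and $y\in B_-$, then again $|x-y|\ge1/4$ and
$\omega_{xy}=e+O(\eps)$. For $|S|\le1$, the contribution is at most
$C\eps^2e^\Theta E_+(x)\mathbf 1_{\omega\cdot e>-1/2}\le CW(x,\omega)$.
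The other two cases are symmetric.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:cloud}}

For $\eps$ small, $I+\cA_{cc}$ is invertible, and we may eliminate the
rod. If $I+\cA$ is surjective, then so is
\begin{equation}\label{eq:schur}
  I+\cA_{bb}-\cA_{bc}(I+\cA_{cc})^{-1}\cA_{cb}.
\end{equation}
By Lemma~\ref{lem:rod}, the last term tends to zero in norm.

Since $\rho$ is even, all these operators commute with the reflection
$(x,\omega)\mapsto(-x,-\omega)$. We restrict them to odd functions. We
identify such a function with its restriction to $B_+$, written in the
variable $\bar x=(x-e)/\eps$, $|\bar x|\le1$. The action of $B_+$ on
itself becomes an operator $\cA_1$ independent of $\eps$ and $\gamma$:
it is \eqref{eq:A} with $\rho$ replaced by $\eta\zeta$. Its norm is
$O(\eta)$ as $\eta\to0$.

Consider now $x=e+\eps\bar x\in B_+$ and $y=-e-\eps\bar y\in B_-$. The
segment $[x,y]$ stays in $\{|x'|\le\eps\}$, where $\beta=1$. Therefore,
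uniformly,
\begin{equation*}
  \theta(x,y)=\Theta+\vartheta(\bar x)+\vartheta(\bar y)+o(1),\qquad
  \vartheta(\bar x)=\eta\int_0^\infty\zeta(\bar x-re)\,dr .
\end{equation*}
Moreover $|x-y|\to2$, $\omega_{xy}\to e$,
$\rho(y)dy=\eps^2\eta\zeta(\bar y)d\bar y$, and
$S(y,\omega_{xy})=-S(\bar y,-\omega_{xy})$ by oddness. As $b$ is $C^1$
and the norm controls $\nabla_\omega S$, the operator \eqref{eq:schur}
takes the form
\begin{equation}\label{eq:rankone}
  S\longmapsto(I+\cA_1+\mathcal E)S-\frac\gamma4\,\ell(S)\,a,
\end{equation}
where
\begin{equation*}
  a(\bar x,\omega)=e^{\vartheta(\bar x)}b(\omega\cdot e),\qquad
  \ell(S)=\eta\int\zeta(\bar y)e^{\vartheta(\bar y)}S(\bar y,-e)\,d\bar y .
\end{equation*}
The operator $\mathcal E$ depends continuously on $\gamma$, and
$\|\mathcal E\|\to0$ as $\eps\to0$, uniformly for $\gamma$ in a compact
interval.

We claim that $\mu=\ell\big((I+\cA_1)^{-1}a\big)$ is positive for $\eta$
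small. Indeed, $\ell(a)=0$ because $b(-1)=0$, and $\ell(\cA_1a)=0$
because $b(-e\cdot\omega)b(\omega\cdot e)=0$ for all $\omega$. The next
term involves
$b(-e\cdot\omega_2)b(\omega_2\cdot\omega_1)b(\omega_1\cdot e)$, which is
positive on a nonempty open set: three deflections by $\pi/3$ reverse a
direction. All the integrands are nonnegative, so
$\ell(\cA_1^2a)\ge c\eta^3$ with $c>0$ independent of $\eta$. The rest of
the Neumann series is $O(\eta^4)$, and the claim follows.

Fix such an $\eta$, and let $\gamma\in[2/\mu,8/\mu]$. For $\eps$ small,
the continuous real function
\begin{equation*}
  \gamma\longmapsto1-\frac\gamma4\,\ell\left((I+\cA_1+\mathcal E)^{-1}a\right)
\end{equation*}
has opposite signs at the two endpoints. At a zero of this function,
\eqref{eq:rankone} has a nontrivial kernel. Being a rank one perturbation
of an invertible operator, it is not surjective. This proves
Proposition~\ref{prop:cloud}.

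\section{The linearized equation}
\label{sec:linear}

Let $N\ge6$ and $z_0=2N+23$, and let $\rho$ be given by
Proposition~\ref{prop:cloud}. The number
\begin{equation*}
  D=\sup_{x,v}\ \nu(v)\int_0^1\rho(x-\tau v)\,d\tau
\end{equation*}
is finite, and it bounds the integral of $\rho$ on every line. We fix
$p\ge\max(N,32e^D)$. The solution to
$(\partial_s+v\cdot\nabla_x)h=\rho\nu h+S$ with $h(0)=0$ is
\begin{equation}\label{eq:T}
  \cT S(s,x,v)=\int_0^s\exp\Big(\nu(v)\int_0^\tau\rho(x-\tau'v)\,d\tau'\Big)
  S(s-\tau,x-\tau v,v)\,d\tau .
\end{equation}
The linearization of \eqref{eq:rev} at $\rho M$, with zero datum at
$s=0$, thus reads $h=\cP h$, where $\cP h=-\cT(\rho Kh)$. This section is
devoted to the following result.

\begin{proposition}\label{prop:linear}
There exists $k\in(z_0-3,z_0-2)$ such that $I-\cP$ is surjective on
$X_k$, and its kernel is nontrivial and finite dimensional.
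\end{proposition}

The integral of $\rho\nu$ against the exponential in \eqref{eq:T} is at
most $e^D$. By Lemma~\ref{lem:gain}, $\cP$ is bounded on $X_k$, and there
exists $Y$ such that $\kappa\le e^{-D}/4$ where $|x-sv|\ge Y$. In
particular,
\begin{equation}\label{eq:far}
  |\cP h|\le\tfrac14\|h\|\varphi\quad\text{where }|x-sv|\ge Y .
\end{equation}
We also have
\begin{equation}\label{eq:volterra}
  \|\cP h\|_s\le\tfrac14\|h\|_s+C\int_0^s\|h\|_{s'}\,ds'
\end{equation}
in each of the following two cases:
\begin{itemize}
\item[(a)] $h$ vanishes for $s\le s_0$, where $s_0>0$ (and $C$ depends on
  $s_0$);
\item[(b)] $k>2+32e^D$.
\end{itemize}
Indeed, in both cases the relevant points where $\kappa>e^{-D}/4$ have
bounded velocity. In case (a), this is because $|v|\le(Y+2)/s_0$ there.
By \eqref{eq:volterra}, $\cP$ is a contraction for the norm
$\sup_se^{-As}\|h\|_s$ if $A$ is large. So $I-\cP$ is invertible on the
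subspace defined by (a), and on the whole of $X_k$ in case (b).

\subsection{Scaling and compactness}

For $\lambda>0$, set $D_\lambda h(s,x,v)=h(s/\lambda,x,\lambda v)$. For
$\lambda\ge1$, let $\cP_\lambda=D_\lambda\cP D_\lambda^{-1}$, which acts
on functions defined for $s\le\lambda$, and
\begin{equation*}
  \varphi_\lambda=\lambda^kD_\lambda\varphi
  =(\lambda^{-2}+|v|^2)^{-k/2}(8p+|x-sv|)^{-p}.
\end{equation*}
The operator $\cP_\lambda$ is given by the same formula as $\cP$, with
$\nu$ replaced by $\nu(\lambda v)/\lambda$, and $K$ by
$K_\lambda=\lambda^{-1}D_\lambda KD_\lambda^{-1}$. The gain part of
$K_\lambda$ is \eqref{eq:gain} with $m=M$, where now $n\cdot v=t/\lambda$
and $|t|<\lambda|v|$. For $\lambda=\infty$, we define $\cP_\infty$ by
replacing $\nu$ with $|v|$, and $K$ with
\begin{equation}\label{eq:Kinf}
  K_\infty u(v)=\frac{2|v|}\pi\int_0^{2\pi}\int_0^\infty
  u(v+r|v|n)\,r\,dr\,d\psi,\qquad n\perp v .
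\end{equation}
This describes collisions with particles at rest. We let these operators
act on functions on
\begin{equation*}
  \Omega=[0,\infty)\times B\times(\R^3\setminus\{0\}).
\end{equation*}
The operator $\cP_\infty$ commutes with every $D_\lambda$. In
\eqref{eq:Kinf}, the argument of $u$ has modulus $\jp r|v|\ge|v|$. The
proof of Lemma~\ref{lem:gain} shows that, for every $k>4$, $\cP_\infty$
has norm at most $8e^D/(k-2)$ for the weight $\varphi_\infty$, and that
it satisfies \eqref{eq:far} for this weight.

The compactness of iterated transport and collision operators is a
classical idea, going back to \cite{Vid70}. We need it uniformly in
$\lambda$.

\begin{lemma}\label{lem:compact}
{\rm (i)} Let $k\ge20$. If $(h_j)$ is bounded in $X_k$, then a
subsequence of $(\cP^4h_j)$ converges locally uniformly.

{\rm (ii)} Let $k>4$ and $\lambda_j\to\infty$, the value
$\lambda_j=\infty$ being allowed. Let $u_j$ be continuous, with
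$|u_j|\le\varphi_{\lambda_j}$. Then a subsequence of
$(\cP_{\lambda_j}^4u_j)$ converges locally uniformly on $\Omega$. If
moreover $u_j\to u$ locally uniformly on $\Omega$, then
$\cP_{\lambda_j}u_j\to\cP_\infty u$ in the same sense.
\end{lemma}

\begin{proof}
We use the following known fact, see \cite{ABP99}. Let
$\Psi_j\to\Psi$ in $C^1_{\rm loc}(\mathcal O;\R^d)$, where $\mathcal O$
is an open subset of a Euclidean space, and let $g_j\to g$ in
$L^1(\mathcal O)$. If $d\Psi$ has rank $d$ almost everywhere, then the
image of the measure with density $g_j$ under $\Psi_j$ converges in total
variation to the image of $g$ under $\Psi$. (By approximation, it
suffices to treat a continuous $g$ supported near a point where $\Psi$ is
a submersion. One then completes $\Psi$ and $\Psi_j$ into diffeomorphisms
by the same coordinates, and changes variables.)

We begin with (ii). Let $K_\lambda^R$ be the gain part of $K_\lambda$,
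restricted to $|t|\le R$ and $r\le R$, and let $\cP_\lambda^R$ be the
corresponding operator. By \eqref{eq:dom} and the decay of $M$, if
$|u|\le\varphi_\lambda$, then
\begin{equation*}
  |(K_\lambda-K_\lambda^R)u|\le\eps_R|v|\varphi_\lambda
  \quad\text{for }\lambda|v|\ge R,\qquad\lim_{R\to\infty}\eps_R=0 .
\end{equation*}
Moreover, $K_\lambda^Ru(v)$ only involves velocities $w$ with
$|w|^2\ge|v|^2-R^2/\lambda^2$. On a compact subset of $\Omega$ and for
$j$ large, replacing $\cP_{\lambda_j}$ by $\cP_{\lambda_j}^R$ in its
first four powers thus causes an error $O(\eps_R)$. So it suffices to
prove (ii) for the truncated operators, for which the last assertion is
clear.

For $Z=(s,x,v_0)\in\Omega$, we can write
\begin{equation}\label{eq:iterate}
  (\cP_\lambda^R)^4u(Z)=\int u\big(\Psi_{\lambda,Z}(\mathbf a)\big)
  g_{\lambda,Z}(\mathbf a)\,d\mathbf a .
\end{equation}
Here $\mathbf a=(\tau_i,t_i,r_i,\psi_i)_{1\le i\le4}$ ranges over a
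bounded set, $v_i=v_{i-1}+r_i|v_{i-1}|n_i$, and
\begin{equation*}
  \Psi_{\lambda,Z}=\Big(s-\sum_{i=1}^4\tau_i,\
  x-\sum_{i=1}^4\tau_iv_{i-1},\ v_4\Big)\in\R^7 .
\end{equation*}
Let $Z_j\to Z$. We measure the azimuths with a frame which is smooth
outside a line not containing $v_0$. Then
$\Psi_{\lambda_j,Z_j}\to\Psi_{\infty,Z}$ in $C^1_{\rm loc}$ on an open
set of full measure, and $g_{\lambda_j,Z_j}\to g_{\infty,Z}$ in $L^1$.

Let us check that $d\Psi_{\infty,Z}$ has rank $7$ almost everywhere. For
$\lambda=\infty$, the increment $w_i=v_i-v_{i-1}$ ranges over a disc in
the plane $v_{i-1}^\perp$. Since $w_2\cdot v_2=|w_2|^2\ne0$, the plane
spanned by $w_1$ and $w_2$ differs from $v_2^\perp$. So $w_1,w_2,w_3$ are
independent almost everywhere, and then the derivatives with respect to
the $\tau_i$ span the directions $(s,x)$ and leave $v_4$ unchanged. By
varying $w_4$, we move $v_4$ in all the directions of $v_3^\perp$.
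Finally, differentiating $(v_4-v_3)\cdot v_3=0$ along a variation
$\dot v_3\in v_2^\perp$ gives
\begin{equation*}
  \dot v_4\cdot v_3=-\dot v_3\cdot(v_4-2v_3).
\end{equation*}
This can be made nonzero unless $v_4-2v_3$ is parallel to $v_2$, which
happens only on a null set. The rank is therefore $7$.

The fact recalled above, applied to $(Z_j)$ and to the constant sequence
$Z$, yields
\begin{equation*}
  (\cP_{\lambda_j}^R)^4u_j(Z_j)-(\cP_{\lambda_j}^R)^4u_j(Z)\longrightarrow0 .
\end{equation*}
The sequence is thus equicontinuous, and the Arzel\`a--Ascoli theorem
applies.

The proof of (i) is simpler. By \eqref{eq:carleman}, $K$ has a kernel
$K(v,w)$, and $v\mapsto K(v,\cdot)$ is continuous with values in
$L^1_{\rm loc}$. Since $K^\sharp\jp\cdot^{-q}\le C\jp\cdot^{1-q}$ for
$q>4$, restricting the four velocity integrals in $\cP^4h$ to
$|v_i|\le R$ causes an error $O(\|h\|/R)$. What is left has the form
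\eqref{eq:iterate}, with $\mathbf a=(\tau_i,v_i)_{1\le i\le4}$ and a
density which is continuous in $Z$ with values in $L^1$. The rank
condition is now immediate.
\end{proof}

\subsection{The limit equation}

We choose $k$ by a Mellin transform in the speed, as is done for elliptic
problems near a conical point \cite{Ko67}.

\begin{lemma}\label{lem:liouville}
For all $k>5$ outside a countable set, the only continuous function $u$
on $\Omega$ such that $u=\cP_\infty u$ and $|u|\le C\varphi_\infty$ is
$u=0$.
\end{lemma}

\begin{proof}
Let $\mathcal Y$ be the space of continuous complex functions $U$ on
$[0,\infty)\times B\times\Sp$, with norm
$\sup(8p+|x-s\omega|)^p|U|$. For $\RE z>4$, extend $U$ to $\Omega$ as
$|v|^{-z}U(s|v|,x,v/|v|)$. The operator $\cP_\infty$ preserves this
homogeneity, so it induces an operator $\cP(z)$ on $\mathcal Y$. The
parameter $z$ only enters through a factor $\jp r^{-z}$ in
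\eqref{eq:Kinf}. Thus $\cP(z)$ is holomorphic, and
$\|\cP(z)\|\le8e^D/(\RE z-2)$.

In each application of $K_\infty$ at a point of $B$, $|x-sv|$ decreases
by at most $4$. By \eqref{eq:far}, $\|(1-\chi)\cP(z)^4\|<1$ if the
compactly supported cutoff $\chi(s)$ is equal to $1$ on a large enough
interval. By Lemma~\ref{lem:compact}~(ii), $\chi\cP(z)^4$ is compact.
Hence $I-\cP(z)^4$ is a holomorphic family of Fredholm operators, and it
is invertible for $\RE z$ large. By the analytic Fredholm theorem, it is
invertible outside a discrete set, and then so is $I-\cP(z)$. We take $k$
such that the line $\RE z=k$ avoids this set.

Let $u$ be as in the statement. With a continuous cutoff in $|v|$, write
$u=u_++u_-$, where $u_+=0$ for $|v|\le1$ and $u_-=0$ for $|v|\ge2$. Set
\begin{equation*}
  w=(I-\cP_\infty)u_+=-(I-\cP_\infty)u_- .
\end{equation*}
The first expression shows that $|w|\le C|v|\varphi_\infty$, and the
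second that $|w|\le C\varphi_\infty/|v|$. Define
\begin{equation*}
  \widehat w(z)=\int_0^\infty\lambda^{z-1}(D_\lambda w)\big|_{|v|=1}\,d\lambda
  \in\mathcal Y,
\end{equation*}
and similarly $\widehat u_\pm$. Then $\widehat w$ is holomorphic for
$|\RE z-k|<1$. By Fubini's theorem,
$(I-\cP(z))\widehat u_\pm(z)=\pm\widehat w(z)$ for
$0<\pm(k-\RE z)<1$. By the choice of $k$,
\begin{equation}\label{eq:boundary}
  \widehat u_+(k-\eps+i\sigma)+\widehat u_-(k+\eps+i\sigma)
  \longrightarrow0\quad\text{as }\eps\to0^+,
\end{equation}
locally uniformly in $\sigma\in\R$. At a fixed point $(s,x,\omega)$, the
left hand side of \eqref{eq:boundary} is the Fourier transform of
\begin{equation*}
  \tau\longmapsto e^{k\tau}\left(e^{-\eps\tau}D_{e^\tau}u_+
  +e^{\eps\tau}D_{e^\tau}u_-\right)(s,x,\omega).
\end{equation*}
These functions converge boundedly to
$e^{k\tau}D_{e^\tau}u(s,x,\omega)$. The Fourier transform of this bounded
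function is therefore the zero distribution, and $u=0$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:linear}}

Fix $k\in(z_0-3,z_0-2)$ as in Lemma~\ref{lem:liouville}, and let
$X=X_k$.
\smallbreak

\noindent\emph{Step 1: a priori estimate.} Let $(h_j)$ be bounded in $X$,
with $(I-\cP)h_j\to0$. We show that a subsequence converges in $X$. Since
$h_j-\cP^4h_j\to0$, Lemma~\ref{lem:compact}~(i) gives a subsequence which
converges locally uniformly to some $h\in X$, and $h=\cP h$ by dominated
convergence. Subtracting $h$, we may assume that $h_j\to0$ locally
uniformly.

Suppose that $\|h_j\|\to c>0$ along a subsequence. Then
$\|\cP h_j\|\to c$, and there are points $Z_j=(s_j,x_j,v_j)$ where
$|\cP h_j|\ge c\varphi/2$. Outside $B$, $\cP h_j/\varphi$ is constant
along characteristics, and it vanishes at $s=0$. So we may take
$x_j\in B$. By \eqref{eq:far}, $s_j|v_j|\le Y+2$ for $j$ large. As
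$|h_j(Z_j)|\ge c\varphi(Z_j)/4$, local convergence forces
$\lambda_j=|v_j|\to\infty$.

Let $u_j=\lambda_j^kD_{\lambda_j}h_j$. Then
$|u_j|\le C\varphi_{\lambda_j}$, and
$(u_j-\cP_{\lambda_j}^iu_j)/\varphi_{\lambda_j}\to0$ uniformly for
$i=1,4$. By Lemma~\ref{lem:compact}~(ii), a subsequence converges locally
uniformly on $\Omega$ to a solution of $u=\cP_\infty u$, with
$|u|\le C\varphi_\infty$. The points $(\lambda_js_j,x_j,v_j/\lambda_j)$
stay in a compact subset of $\Omega$, so $u\ne0$. This contradicts
Lemma~\ref{lem:liouville}.

The property just proved implies that $\ker(I-\cP)$ is finite
dimensional, and that
\begin{equation}\label{eq:apriori}
  \operatorname{dist}\big(h,\ker(I-\cP)\big)\le C\|(I-\cP)h\|,\quad h\in X .
\end{equation}

\noindent\emph{Step 2: surjectivity.} Let $G\in X$, and
$G_j=\chi(js)G$, where $\chi$ is continuous, equal to $0$ on $[0,1]$ and
to $1$ on $[2,\infty)$. By case (a) above, the equation
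$(I-\cP)h_j=G_j$ has a solution. By \eqref{eq:apriori}, we can choose
$(h_j)$ bounded in $X$. We have
\begin{equation}\label{eq:four}
  h_j=G_j+\cP G_j+\cP^2G_j+\cP^3G_j+\cP^4h_j .
\end{equation}
For $s>0$, $\cP^iG_j\to\cP^iG$ pointwise. By
Lemma~\ref{lem:compact}~(i), a subsequence of $(h_j)$ thus converges
pointwise, for $s>0$, to some $h\in X$. Dominated convergence and
continuity give $(I-\cP)h=G$.
\smallbreak

\noindent\emph{Step 3: the kernel is not trivial.} Suppose that it is.
Then $I-\cP$ is invertible on $X_k$. By case (b), it is also invertible
on $X_{k'}\subset X_k$ for some $k'>z_0$, and the two inverses agree. Let
$G$ be continuous, with compact support in
$(0,\infty)\times\R^3\times(\R^3\setminus\{0\})$. For $\lambda$ large,
$D_\lambda^{-1}G$ has norm $O(\lambda^k)$ in $X_k$, and
$O(\lambda^{k'})$ in $X_{k'}$. So
$u_\lambda=D_\lambda(I-\cP)^{-1}D_\lambda^{-1}G$ is bounded by
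$C\varphi_\lambda$ for both exponents, and
$(I-\cP_\lambda)u_\lambda=G$. We expand $u_\lambda$ as in
\eqref{eq:four}, and apply Lemma~\ref{lem:compact}~(ii). In the limit, we
obtain a continuous function $u$ on $\Omega$ such that
\begin{equation}\label{eq:limit}
  u-\cP_\infty u=G,\qquad
  |u|\le C\min\big(|v|^{-k},|v|^{-k'}\big)(1+s|v|)^{-p}.
\end{equation}
Since $k+1<z_0<k'+1$, the integral
\begin{equation*}
  \widetilde u(x,\omega)=\int_0^\infty\int_0^\infty
  u(s,x,\lambda\omega)\,\lambda^{z_0-1}\,ds\,d\lambda
\end{equation*}
converges absolutely, and defines an element of $C(B\times\Sp)$. In
\eqref{eq:Kinf} with $v=\lambda\omega$, set
$\omega'=(\omega+rn)/\jp r$. Then $\omega\cdot\omega'=1/\jp r$ and
$r\,dr\,d\psi=(\omega\cdot\omega')^{-3}d\omega'$, whence
\begin{equation*}
  \frac1\lambda K_\infty u(\lambda\omega)=\frac2\pi
  \int_{\omega\cdot\omega'>0}
  u\Big(\frac{\lambda\omega'}{\omega\cdot\omega'}\Big)
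  \frac{d\omega'}{(\omega\cdot\omega')^3}.
\end{equation*}
Integrating against $\lambda^{z_0-1}ds\,d\lambda$, we get
$\cK\widetilde u$. In \eqref{eq:T}, the change of variable
$r=\lambda\tau$ produces the factor $1/\lambda$ and the operator $\cJ$.
Therefore \eqref{eq:limit} implies
\begin{equation*}
  (I+\cJ\cK)\widetilde u=\widetilde G .
\end{equation*}
Now $\widetilde G$ is an arbitrary element of $C(B\times\Sp)$. This
contradicts Proposition~\ref{prop:cloud}, and the proof of
Proposition~\ref{prop:linear} is complete.

\section{Finite time merging: proof of Theorem~\ref{theo:merge}}
\label{sec:merge}

Let $\rho$, $p$ and $k$ be as in Section~\ref{sec:linear}. Since
$k\ge2N$, $p\ge N$ and $\jp x\le C\jp v(8p+|x-sv|)$, we have
\begin{equation}\label{eq:decay}
  \varphi\le C\jp x^{-N}\jp v^{-N}.
\end{equation}
By Proposition~\ref{prop:linear}, $I-\cP$ has a bounded right inverse
$\mathcal R$, and there exists $h_*=\cP h_*$ with $\|h_*\|=1$.

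Let $T=\delta$ be small. We first build a solution with a positive tail,
which leaves room for a perturbation of either sign. Let $F$ be given by
Proposition~\ref{prop:cauchy}, with
\begin{equation*}
  F(T)=\rho M+\delta\varphi(T).
\end{equation*}
We extend $g=F-\rho M$ to $T\le s\le1$ as a constant along
characteristics. Then $g\in X$ and $\|g\|\le C_0\delta$. Set
\begin{equation*}
  \cN(h)=-\cT\big(Q(g,h)+Q(h,g)+Q(h,h)\big).
\end{equation*}
We have $\cN(0)=0$. By Lemma~\ref{lem:bilinear}, if
$\|h\|,\|h'\|\le\delta$, then
\begin{equation}\label{eq:lip}
  \|\cN(h)-\cN(h')\|_s\le C\delta\|h-h'\|_s,\quad0\le s\le1,
\end{equation}
with $C$ independent of $\delta$. For $\delta$ small and every
$\xi\in[0,1]$, the equation
\begin{equation}\label{eq:fixed}
  h_\xi=\frac{\xi\delta}2h_*+\mathcal R\cN(h_\xi)
\end{equation}
has therefore a unique solution with $\|h_\xi\|\le\delta$. Applying
$I-\cP$, we find $h_\xi=\cP h_\xi+\cN(h_\xi)$. In other words,
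$h_\xi(0)=0$, and on $[0,T]$,
\begin{equation*}
  (\partial_s+v\cdot\nabla_x)h_\xi=-Q(F,h_\xi)-Q(h_\xi,F)-Q(h_\xi,h_\xi).
\end{equation*}
Thus $F_\xi=F+h_\xi$ solves \eqref{eq:rev} on $[0,T]$, and
$F_\xi(0)=F(0)$ does not depend on $\xi$.

We have $0\le F_\xi(T)-\rho M\le2\delta\varphi(T)$, and
$|F_\xi-\rho M|\le(C_0+1)\delta\varphi\le r_0\varphi$. So $F_\xi$ is the
solution provided by Proposition~\ref{prop:cauchy} for the datum
$F_\xi(T)$. In particular, it is nonnegative.

It remains to see that these data are distinct. Suppose that
$F_\xi(T)=F_{\xi'}(T)$. By the uniqueness part of
Proposition~\ref{prop:cauchy}, $d=h_\xi-h_{\xi'}$ vanishes for $s\le T$.
We may then use \eqref{eq:volterra} in case (a). Together with
\eqref{eq:lip}, it gives
\begin{equation*}
  \|d\|_s\le\Big(\frac14+C\delta\Big)\|d\|_s+C_T\int_0^s\|d\|_{s'}\,ds',
  \quad0\le s\le1 .
\end{equation*}
Hence $d=0$ on $[0,1]$, and \eqref{eq:fixed} shows that $\xi=\xi'$.

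In view of \eqref{eq:decay}, the functions
$f_\xi(t,x,v)=F_\xi(T-t,x,-v)$ have all the properties stated in
Theorem~\ref{theo:merge}, provided that $\delta$ is small enough.

\end{document}
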